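\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand\CA{{\mathscr A}}
\newcommand\CE{{\mathscr E}}
\newcommand\BBR{{\mathbb R}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remarks}[equation]{Remarks}

\begin{document}

\title{Simplicial arrangements of rank at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real hyperplane arrangement is simplicial if all its regions are simplicial cones. Coxeter arrangements and their restrictions are the basic examples. Gr\"unbaum conjectured that in rank three there are only finitely many simplicial arrangements outside the known infinite families. In higher rank, classifications have been available only under extra hypotheses, such as being crystallographic or supersolvable.

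We prove the analogue of Gr\"unbaum's conjecture simultaneously for all ranks at least four. Apart from finitely many combinatorial types, every irreducible simplicial arrangement of rank at least four is a restriction of a Weyl arrangement of classical type. With the same exceptions, these arrangements are therefore inductively free and satisfy Solomon's product formula.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The reflection arrangement of a finite Coxeter group has three conspicuous properties. Its regions are simplicial cones, it is inductively free \cite{BC}, and the rank-generating function of its poset of regions factors according to the exponents \cite{Sol}. R\"ohrle \cite{Roe} investigated whether the last two properties persist for the subarrangements of ideal type of a Weyl arrangement. Both are now known to do so, see \cite{CRS} and \cite{AHMMS}. In \cite[\S 5]{Roe} he also records a simplicial arrangement of rank three which is inductively free but, as Terao had observed, violates the product formula.

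This paper is about the first property. We show that from rank four onwards it comes very close to characterizing the restrictions of Weyl arrangements.

\subsection{Simplicial arrangements}

Let $\CA$ be a central, essential arrangement in $V=\BBR^\ell$. It is called \emph{simplicial} if each of its regions is an open simplicial cone. Such arrangements were first considered by Melchior \cite{Mel}. They are the setting of Deligne's $K(\pi,1)$ theorem \cite{Del}, and they are exactly the arrangements whose poset of regions is a lattice for every base region \cite{BEZ}. A product is simplicial if and only if its factors are, so we concentrate on irreducible arrangements.

\begin{defn}
For $\ell\ge3$ and $0\le k\le \ell$, let $D_\ell^k$ be the arrangement with defining polynomial
\[
x_1\cdots x_k\prod_{1\le i<j\le \ell}(x_i^2-x_j^2).
\]
An arrangement of rank $\ell\ge3$ is \emph{classical} if it is linearly isomorphic to the Weyl arrangement of type $A_\ell$ or to some $D_\ell^k$.
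\end{defn}

Thus $D_\ell^0$ and $D_\ell^\ell$ are the Weyl arrangements of types $D_\ell$ and $B_\ell$. In general $D_\ell^k$ is a restriction of the Weyl arrangement of type $D_{\ell+k}$, so all classical arrangements are simplicial.

In rank three, two infinite families of irreducible simplicial arrangements are known, both derived from regular polygons. Gr\"unbaum \cite{Gr71,Gr09} catalogued further examples and conjectured that there are only finitely many of those. This is open; see \cite{Cun12}, \cite{PT} and \cite{Cun26} for partial and related results. A catalogue in rank four was compiled by Gr\"unbaum and Shephard \cite{GS}. Geis \cite{Geis} extended it, and proved finiteness for the simply laced arrangements of rank four whose characteristic polynomial splits over $\BBR$. In arbitrary rank, Cuntz and Heckenberger \cite{CH} classified the crystallographic simplicial arrangements, and Cuntz and M\"ucksch \cite{CM} the supersolvable ones.

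\subsection{The classification}

Our main result needs no hypothesis of this kind.

\begin{theorem}
\label{thm:main}
There is an integer $N$ such that every irreducible simplicial arrangement of rank at least $4$ with more than $N$ hyperplanes is classical.
\end{theorem}

Since $N$ does not depend on the rank, the exceptions fall into finitely many combinatorial types altogether. We deduce Theorem \ref{thm:main} from the next two results.

\begin{theorem}
\label{thm:four}
The number of hyperplanes in an irreducible simplicial arrangement of rank $4$ is bounded by an absolute constant.
\end{theorem}

\begin{theorem}
\label{thm:large}
There is an integer $\ell_0$ such that every irreducible simplicial arrangement of rank at least $\ell_0$ is classical.
\end{theorem}

The first step is an explicit bound, which shows why the regular polygons have no counterpart in higher rank.

\begin{theorem}
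\label{thm:mult}
In an irreducible simplicial arrangement of rank at least $4$, every subspace of codimension $2$ lies on at most $34$ hyperplanes.
\end{theorem}

\subsection{Freeness and the Poincar\'e polynomial}

For a region $B$ of $\CA$, let $\zeta(P(\CA,B),t)$ be the polynomial which counts the regions of $\CA$ by the number of hyperplanes separating them from $B$. Restrictions of Weyl arrangements are inductively free \cite{BC}. M\"oller and R\"ohrle \cite{MR} established Solomon's formula for all such restrictions outside type $E_8$. So Theorem \ref{thm:main} has the following consequence.

\begin{corollary}
Let $\CA$ be an irreducible simplicial arrangement of rank $\ell\ge4$ with more than $N$ hyperplanes. Then $\CA$ is inductively free. If $e_1,\dots,e_\ell$ are its exponents, then for a suitable region $B$
\[
\zeta(P(\CA,B),t)=\prod_{i=1}^\ell(1+t+\dots+t^{e_i}).
\]
\end{corollary}

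\begin{remarks}
(i). Our proofs give no usable values for $N$ or $\ell_0$, so we do not obtain a list of the exceptions. Type $E_8$ shows that $\ell_0\ge9$. Gr\"unbaum's conjecture in rank three is not settled here.

(ii). Manecke and Sanyal \cite{MS} showed that an arrangement with an inscribed zonotope is simplicial, and conjectured that it is a restriction of a reflection arrangement. For irreducible arrangements of rank at least $4$, Theorem \ref{thm:main} confirms this up to finitely many combinatorial types.
\end{remarks}

The paper is arranged as follows. Section \ref{s:prelim} fixes notation and states the results we quote. In Section \ref{s:three} we show that in rank three the number of vertices on any line is at least a fixed proportion of the number of lines. This gives Theorem \ref{thm:mult}. In Section \ref{s:four} we attach to a large arrangement of rank four a point set which has many partial homotheties but few points on any line. Additive combinatorics excludes such a set, and Theorem \ref{thm:four} follows. In Section \ref{s:large} we deduce that the number of hyperplanes is at most quadratic in the rank. In large rank, Ramsey's theorem then forces all irreducible localizations of rank $8$ to be classical, and their reflections glue to a finite reflection group.

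Our general references are \cite{Bou} and \cite{OT}.

\section{Recollections and Preliminaries}
\label{s:prelim}

\subsection{Roots and flats}

It is convenient to work in the dual space. A \emph{root} is any $\alpha\in V^*$ with $\ker\alpha\in\CA$; so nonzero multiples of roots are roots. A \emph{flat} is a subspace of $V^*$ spanned by roots. Its \emph{rank} is its dimension, and an \emph{$r$-flat} is a flat of rank $r$. The flats are the annihilators of the members of the intersection lattice, and the $1$-flats correspond to the hyperplanes.

The roots in a flat $Y$ define an essential arrangement in $Y^*$, a localization of $\CA$, which we also denote by $Y$. For flats $X\subseteq Y$, the nonzero images in $Y/X$ of the roots in $Y$ define a restriction of this localization. We denote it by $Y/X$, and its number of hyperplanes by $|Y/X|$.

An arrangement is \emph{reducible} if its roots lie in the union of two complementary proper subspaces. Two irreducible flats with a common root span an irreducible flat. If $X$ is irreducible and of corank one in $Y$, then $Y$ is irreducible if and only if $|Y|\ge|X|+2$.

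\subsection{Bases and their graphs}

From now on $\CA$ is simplicial. The \emph{base} of a region consists of the roots which define its walls and are positive on it, taken up to positive scalars. It is a basis of $V^*$, and the nonzero coordinates of any root in this basis have a common sign. The base elements which occur in a root form its \emph{support}.

Let $X\subseteq Y$ be flats. Then $Y/X$ is simplicial. A base of $X$ and a base of $Y/X$ determine a unique base of $Y$ which contains the first and induces the second. In particular, every flat is spanned by part of a base.

The graph of a base $\Delta$ has vertex set $\Delta$, where $\alpha$ and $\beta$ are joined if $|\langle\alpha,\beta\rangle|\ge3$. Crossing the wall $\alpha$ replaces $\Delta$ by the base
\begin{equation}
\label{eq:cross}
\{-\alpha\}\cup\{\beta+c_\beta\alpha\mid \beta\in\Delta\setminus\{\alpha\}\},
\end{equation}
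where $c_\beta\ge0$ is maximal such that $\beta+c_\beta\alpha$ is a root. So $c_\beta>0$ exactly when $\beta$ is joined to $\alpha$. These graphs, and the irreducibility statements in the next lemma, appear in \cite{CM}. We include the short proofs.

\begin{lemma}
\label{lem:graph}
Let $\Delta$ be a base of $\CA$.
\begin{itemize}
\item[(i)] $\CA$ is irreducible if and only if $\Delta$ is connected.
\item[(ii)] If $\CA$ is irreducible, then so is $V^*/X$ for every proper flat $X$.
\item[(iii)] Every nonempty connected subset of $\Delta$ is the support of a root.
\item[(iv)] If $\ell\ge2$, a real function on the roots which is linear on each $2$-flat extends to a linear function on $V^*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). A reducible arrangement clearly has a disconnected base. Conversely, let $\Delta=J\sqcup K$ with no edges between $J$ and $K$. It suffices to show that $(-J)\cup K$ is a base, for then a comparison of signs puts every root in $\langle J\rangle$ or $\langle K\rangle$. If $|J|=1$, this is \eqref{eq:cross}. In general, crossing a wall $\alpha\in J$ leaves $K$ unchanged. It creates no edge between $\beta+c_\beta\alpha$ and $\gamma$ for $\beta\in J$, $\gamma\in K$, by the case already treated, applied to the isolated vertex $\gamma$ in $\langle\alpha,\beta,\gamma\rangle$. So we can pass from $J$ to $-J$ by successive crossings without changing $K$.

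(ii). By induction we may take $X=\langle\alpha\rangle$ with $\alpha\in\Delta$. Edges not containing $\alpha$ persist in the base of $V^*/X$. It remains to see that any two neighbours $\beta,\gamma$ of $\alpha$ become joined. Otherwise all roots of $\langle\alpha,\beta,\gamma\rangle$ lie in $\langle\alpha,\beta\rangle\cup\langle\alpha,\gamma\rangle$. In the affine chart $\alpha=1$ this arrangement is a grid with a rectangular region, which is impossible.

(iii). We may assume that the subset is $\Delta$. Fix $\beta\in\Delta$ and put $J=\Delta\setminus\{\beta\}$. There is a base $(-J)\cup\{\beta'\}$ with $\beta'=\beta+\sum_{\alpha\in J}b_\alpha\alpha$. In a root with $\beta$-coordinate $1$, the $\alpha$-coordinate therefore lies in $[0,b_\alpha]$. By (ii), the quotient by $\langle J\setminus\{\alpha\}\rangle$ is irreducible, so some root involves both $\alpha$ and $\beta$. Hence all $b_\alpha$ are positive.

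(iv). Subtract the linear function which agrees with the given one on $\Delta$. By \eqref{eq:cross} the difference vanishes on every base, hence on every root.
\end{proof}

By (i), if $\CA$ is irreducible, each irreducible flat lies in an irreducible flat of every larger rank up to $\ell$.

\subsection{The polytope of a flat of corank one}

Let $X\subset Y$ be flats with $\dim Y/X=1$. Fix a coset of $X$ in $Y$ other than $X$, and let $\Pi(X,Y)$ be the convex hull of the roots in this coset. For each base $J$ of $X$, the coset contains a unique root $\beta_J$ such that $J\cup\{\beta_J\}$ is a base of $Y$.

\begin{lemma}
\label{lem:polytope}
Suppose that $Y$ is irreducible, and write $\Pi=\Pi(X,Y)$.
\begin{itemize}
\item[(i)] The vertices of $\Pi$ are the $\beta_J$, and the regions of $X$ subdivide the normal fan of $\Pi$. Each region of $X$ has a wall across which $\beta_J$ changes.
\item[(ii)] $\dim\Pi=\dim X$.
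\item[(iii)] If $X=X_1\oplus X_2$ and every root of $X$ lies in $X_1$ or $X_2$, then $\Pi$ is a translate of $\Pi_1\times\Pi_2$ for polytopes $\Pi_i\subset X_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Each root in the coset is $\beta_J$ plus a nonnegative combination of $J$. So every functional in the region of $J$ takes its minimum on $\Pi$ at $\beta_J$ only. Since $\beta_J$ has a neighbour in $J$, (i) follows from \eqref{eq:cross}.

For (ii), enlarge $\{\beta_J\}$ one element at a time through connected subsets of $J\cup\{\beta_J\}$. Lemma \ref{lem:graph}(iii) gives roots in $\Pi$ with these supports, and they are affinely independent.

For (iii), write $J=J_1\sqcup J_2$ with $J_i\subset X_i$. Crossing a wall in $X_i$ changes $\beta_J$ by an element of $X_i$. Thus, relative to a fixed origin in the coset, the $X_i$-component of $\beta_J$ depends only on $J_i$.
\end{proof}

\subsection{Results from combinatorics}

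Besides the theorems of Sylvester--Gallai and Ramsey, we use the following four results.

\begin{theorem}[Szemer\'edi--Trotter \cite{ST}]
\label{thm:ST}
For $k\ge2$, the number of lines containing at least $k$ out of $n$ given points of the real projective plane is $O(n^2/k^3+n/k)$.
\end{theorem}

\begin{theorem}[Elekes \cite{Ele}]
\label{thm:elekes}
For each $\varepsilon>0$ there is a $\delta>0$ with the following property. If $S\subset\BBR$ has at most $n$ elements, and each of at least $\varepsilon n$ given lines contains at least $\varepsilon n$ points of $S\times S$, then at least $\delta n$ of these lines are parallel or pass through one point.
\end{theorem}

A \emph{proper progression} of dimension $r$ is a set $\{v_0+\sum_{i=1}^r k_iv_i\mid k_i\in\{1,\dots,n_i\}\}$ in which all the sums are distinct.

\begin{theorem}[Balog--Szemer\'edi \cite{BS} and Freiman; see {\cite[Ch.~2, 5]{TV}}]
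\label{thm:BSF}
For each $\varepsilon>0$ there are $\delta>0$ and $r$ with the following property. Let $\Omega$ be a finite subset of a real vector space in which $y_1-y_2=y_3-y_4$ has at least $\varepsilon|\Omega|^3$ solutions. Then there is a proper progression $Q$ of dimension at most $r$ with $|Q\cap\Omega|\ge\delta\max(|Q|,|\Omega|)$.
\end{theorem}

The last result is the growth rate theorem for matroids, specialized to real representable ones. Its exponential alternative does not occur, because finite projective planes are not representable over $\BBR$.

\begin{theorem}[Geelen--Kung--Whittle \cite{GKW}]
\label{thm:GKW}
For each $q$ there is a $c$ with the following property. If a real arrangement of rank $r$ satisfies $|Y/X|\le q$ for all flats $X\subset Y$ with $\dim Y/X=2$, then it has at most $cr^2$ hyperplanes.
\end{theorem}

\section{Simplicial arrangements of rank three}
\label{s:three}

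We view an arrangement $Y$ of rank three as an arrangement of lines in the real projective plane. Its vertices correspond to the $2$-flats $L$, and a vertex is \emph{double} if $|L|=2$. The line corresponding to a $1$-flat $p$ carries $|Y/p|$ vertices.

\begin{lemma}
\label{lem:three}
Let $Y$ be irreducible and simplicial of rank $3$.
\begin{itemize}
\item[(i)] No two consecutive vertices on a line are double.
\item[(ii)] For each $2$-flat $L$, the polygon $\Pi(L,Y)$ has at least $|L|$ vertices.
\item[(iii)] There are four affinely independent vectors in $Y$ all of whose pairwise differences are roots. In particular, $|Y|\ge6$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because all bases are connected. By Lemma \ref{lem:polytope}(i), each of the $2|L|$ regions of $L$ is bounded by a ray of the normal fan of $\Pi(L,Y)$, which gives (ii).

By the Sylvester--Gallai theorem there is a $2$-flat $L$ with $|L|=2$. By Lemma \ref{lem:polytope}, $\Pi(L,Y)$ is a parallelogram with vertices $\alpha$, $\alpha+\beta$, $\alpha+\gamma$, $\alpha+\beta+\gamma$, where $\beta$ and $\gamma$ are roots. The vectors $0$, $\beta$, $\alpha+\beta$, $\alpha+\beta+\gamma$ satisfy (iii).
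\end{proof}

\begin{corollary}
\label{cor:quad}
Let $\CA$ be simplicial of any rank. Let $u_1,\dots,u_4\in V^*$ be affinely independent, and suppose that $u_1-u_2$, $u_2-u_3$, $u_3-u_4$ and $u_4-u_1$ are roots. If every root in their span is proportional to some $u_i-u_j$, then $u_1-u_3$ and $u_2-u_4$ are roots.
\end{corollary}

\begin{proof}
The span is an irreducible $3$-flat, so it has at least six hyperplanes.
\end{proof}

The next inequality drives everything that follows. The second half of its proof is the standard argument for the zone theorem, cf.~\cite{CGL,EOS}.

\begin{proposition}
\label{prop:zone}
Let $Y$ be irreducible and simplicial of rank $3$. Then $|Y|\le 9|Y/p|+1$ for every $1$-flat $p$.
\end{proposition}

\begin{proof}
Put the line $p$ at infinity. The other lines form $s=|Y/p|$ parallel classes, of sizes $a_1,\dots,a_s$ say. Let $\CE$ be the affine arrangement consisting of the outermost lines of all classes, so that $|\CE|\le2s$. We count the pairs consisting of an unbounded region of $\CE$ and a bounded edge of that region. Let $b$ be their number.

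Consider a class of size $a\ge2$, and make it vertical. Since all regions of $Y$ are triangles, the upper envelope of the non-vertical lines is straight between any two consecutive vertical lines. It bends at each of its vertices which is not double. By Lemma \ref{lem:three}(i), it bends on at least $\lfloor(a-2)/2\rfloor$ of the inner vertical lines. So between the two outermost vertical lines it has at least $(a-1)/2$ straight pieces. These are the bounded edges of an unbounded region of $\CE$. The same applies to the lower envelope. Therefore
\[
b\ge\sum_{j=1}^s(a_j-1)=|Y|-1-s.
\]

Now choose coordinates in which no line is horizontal. We claim that the regions of $\CE$ which are unbounded above have in total at most $2|\CE|$ edges on their left boundaries. Insert the lines in their order from left to right at large height. When a line is inserted, only the rightmost of these regions gives rise to two regions that are unbounded above, and the new line meets its boundary at most once. So at most one old left edge is counted twice, and the new line supplies one left edge. This proves the claim.

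By symmetry, the unbounded regions have at most $8|\CE|$ edges in total. Each of the $2|\CE|$ unbounded edges is counted twice. Hence $b\le4|\CE|\le8s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Let $L$ be a $2$-flat with $m=|L|\ge3$. Passing to an irreducible $4$-flat containing $L$, we may assume that $\ell=4$. Fix a $1$-flat $p\subset L$. Then $V^*/p$ is irreducible of rank $3$. The vertices on its line $L/p$ correspond to the $3$-flats $X\supset L$. If there are $s$ of them, Proposition \ref{prop:zone} gives
\[
\sum_X(|X/p|-1)=|V^*/p|-1\le9s.
\]
By Lemma \ref{lem:three}(i), at least half of these $X$ satisfy $|X/p|\ge3$, and any such $X$ is irreducible. Its polygon $\Pi(L,X)$ has at least $m$ vertices, at most two of which are congruent modulo $p$. So $|X/p|-1\ge m/2$. All other summands are at least $1$. Thus $\frac s2(1+\frac m2)\le9s$, that is, $m\le34$.
\end{proof}

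\section{Simplicial arrangements of rank four}
\label{s:four}

In this section $\CA$ is irreducible and simplicial of rank $4$, and $n=|\CA|$ is large. Implied constants and the constants $c_i>0$ are absolute. By Theorem \ref{thm:mult}, only $O(n^2)$ triples of hyperplanes are linearly dependent.

\begin{lemma}
\label{lem:triples}
For every $K\ge100$, the number of triples of hyperplanes which span a $3$-flat $X$ with $|X|>K$ is $O(n^3/K+n^{5/2})$.
\end{lemma}

\begin{proof}
We first show that $|X|=O(\sqrt n)$ for every $3$-flat $X$. If $X$ is reducible, then $|X|\le35$. Let $X$ be irreducible. The three-dimensional polytope $\Pi=\Pi(X,V^*)$ has at most $n$ vertices, hence at most $2n$ facets. Given a base $J$ of $X$, choose a neighbour $\alpha\in J$ of $\beta_J$ and a neighbour $\gamma\in J$ of $\alpha$, and put $L=\langle\alpha,\gamma\rangle$. Then $L+\langle\beta_J\rangle$ is irreducible. By Lemma \ref{lem:polytope}(ii), the face $\Pi\cap(\beta_J+L)$ is a facet. This facet determines $L$, and $L$ is spanned by part of only $4|L|\le136$ bases of $X$. So $X$ has $O(n)$ regions, and hence $O(n)$ vertices. On the other hand it has at least $\binom{|X|}2/\binom{34}2$ vertices. The assertion follows.

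Now fix the first member $p$ of the triple. The $1$-flats of $V^*/p$ are at most $n$ points of a real projective plane, and each comes from at most $33$ hyperplanes of $\CA$. A $3$-flat $X\supset p$ with $|X|>K$ gives a line containing between $K/34$ and $O(\sqrt n)$ of these points. Summing Theorem \ref{thm:ST} over dyadic ranges, we find that $O(n^2/K+n^{3/2})$ pairs of points lie on such lines. Now sum over $p$.
\end{proof}

\begin{lemma}
\label{lem:many}
There are at least $c_1n^3$ irreducible $3$-flats.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:triples}, at least half of all triples span $3$-flats of bounded size. So there are at least $c_0n^3$ flats of rank $3$, and hence at least $c_0n^3/4$ bases. Each base contains three elements which span an irreducible flat.

The number of bases having a part which spans a given $3$-flat $X$ is twice the number of regions of $X$. This is at most $16$ times the number of triples spanning $X$. By Lemma \ref{lem:triples}, for a large constant $K$ the flats with $|X|>K$ account for at most $c_0n^3/8$ bases. Each remaining flat accounts for boundedly many.
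\end{proof}

A \emph{homothety} of $V^*$ is a map $h(y)=ay+b$ with $a\in\BBR\setminus\{0\}$ and $b\in V^*$. For a finite set $\Omega\subset V^*$, put $r(h)=|\Omega\cap h^{-1}\Omega|$.

\begin{lemma}
\label{lem:homothety}
Fix $\varepsilon>0$. Let $\Omega\subset V^*$ have at most $34n$ points, and at most $34$ on any affine line. If $n$ is large enough in terms of $\varepsilon$, then fewer than $\varepsilon n$ homotheties satisfy $r(h)\ge\varepsilon n$.
\end{lemma}

\begin{proof}
Suppose that there are $\lceil\varepsilon n\rceil$ such homotheties. Choose a generic linear function $f$ on $V^*$, and associate with $h(y)=ay+b$ the line $v=au+f(b)$ in $\BBR^2$. These lines are distinct, and each contains at least $\varepsilon n$ points of $f(\Omega)\times f(\Omega)$. By Theorem \ref{thm:elekes} there is a set $H$ of at least $\delta n$ of the homotheties whose lines are concurrent or parallel, where $\delta>0$ depends only on $\varepsilon$.

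Suppose that the lines are concurrent. Then the ratios $a$ are distinct and the points $(a,f(b))$ are collinear. As $f$ is generic, the points $(a,b)$ are collinear too. So there are $y_0,b_0$ such that each $h\in H$ has the form $h(y)=a(y-y_0)+b_0$. For $y\ne y_0$, the points $h(y)$ with $h\in H$ are distinct and collinear. Hence
\[
\varepsilon n|H|\le\sum_{h\in H}r(h)\le34|\Omega|+|H|,
\]
which is false for large $n$.

So all $h\in H$ have the same ratio $a$. Let $\nu(v)$ be the number of ways of writing $v$ as a difference of two elements of $\Omega$. By the Cauchy--Schwarz inequality,
\[
\sum_v\nu(v)^2\ge\sum_v\nu(v)\nu(av)\ge\sum_{h\in H}r(h)^2\ge\delta\varepsilon^2n^3 .
\]
Since $\varepsilon n\le|\Omega|\le34n$, Theorem \ref{thm:BSF} yields a proper progression $Q$ of bounded dimension and of size proportional to $n$, a fixed proportion of which lies in $\Omega$. Partition $Q$ into arithmetic progressions along its longest side. Their length tends to infinity with $n$, so one of them contains more than $34$ points of $\Omega$. This is a contradiction.
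\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Suppose that $n$ is large. In each irreducible $3$-flat choose a tetrahedron as in Lemma \ref{lem:three}(iii). By Lemma \ref{lem:many}, there is a root $\pi$ parallel to an edge of at least $c_1n^2$ of these tetrahedra. After a homothety, each of those has vertices $0,\pi,y,y'$ with $y,y'$ in
\[
\Omega=\{y\in V^*\setminus\BBR\pi\mid y\text{ and }y-\pi\text{ are roots}\}.
\]
An element $y$ of $\Omega$ is determined by the $1$-flats $\langle y\rangle$ and $\langle y-\pi\rangle$, both of which lie in $\langle y,\pi\rangle$. By Theorem \ref{thm:mult}, each $1$-flat therefore contains at most $34$ points of $\Omega$, and $|\Omega|\le34n$. The points of $\Omega$ on an affine line which misses $0$ are non-proportional roots in a space of dimension two. So every affine line contains at most $34$ points of $\Omega$.

Join $y,y'\in\Omega$ if $y-y'$ is a root, and call $\langle y-y'\rangle$ the \emph{direction} of this edge. Distinct $3$-flats $\langle\pi,y,y'\rangle$ give distinct edges, so this graph has at least $c_1n^2$ edges. By the Cauchy--Schwarz inequality it has at least $c_2n^4$ closed walks of length four.

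Such a walk is determined, up to $34^3$ choices, by its starting point and its first three directions. By Lemma \ref{lem:triples} there is thus a constant $K$ such that, for at least $c_2n^4/2$ of the walks, these three directions span a $3$-flat $X$ with $|X|\le K$. The fourth direction lies in $X$ as well. So these walks have at most $Kn^3$ different sequences of directions, and at least $c_3n^5$ ordered pairs of them have the same sequence.

Four vectors spanning a space of dimension three satisfy only one linear relation, up to a scalar. Hence the two walks in such a pair differ by a homothety. Summing over the homotheties with $r(h)\ge2$, we obtain
\begin{equation}
\label{eq:fourth}
\sum_h r(h)^4\ge c_3n^5 .
\end{equation}
On the other hand, $h$ is determined by two distinct points $y,y'$ and their images, and $h(y')$ lies on the line through $h(y)$ parallel to $y-y'$. So $\sum_hr(h)(r(h)-1)\le34|\Omega|^3$, and $\sum_hr(h)^2=O(n^3)$. For a small constant $c_4$, the terms with $r(h)<c_4n$ therefore contribute at most $c_3n^5/2$ to \eqref{eq:fourth}. Every other term is at most $(34n)^4$. Hence at least $c_5n$ homotheties satisfy $r(h)\ge c_4n$, contrary to Lemma \ref{lem:homothety}.
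\end{proof}

\section{Simplicial arrangements of large rank}
\label{s:large}

In this section $\CA$ is irreducible and simplicial of rank $\ell\ge4$.

\subsection{Quadratic growth}

\begin{lemma}
\label{lem:quadratic}
There is an absolute constant $c$ such that $|Y/X|\le c\,(\dim Y/X)^2$ for all flats $X\subseteq Y$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:GKW} it suffices to bound $|Y/X|$ when $\dim Y/X=2$. Extend $X$ to a flat $X'$ of corank $2$ in $V^*$ with $X'\cap Y=X$, and choose a flat $X''\subset X'$ of corank $4$ in $V^*$. Then $|Y/X|\le|V^*/X'|\le|V^*/X''|$. The last number is bounded, by Lemma \ref{lem:graph}(ii) and Theorem \ref{thm:four}.
\end{proof}

\subsection{Flats of rank eight}

Fix an irreducible $8$-flat $F$. Let $G$ be the group of homotheties $z\mapsto az+f$ of $V^*$ with $f\in F$.

\begin{lemma}
\label{lem:frame}
If $\ell$ exceeds an absolute constant, then there are vectors $z_1,\dots,z_4$, linearly independent modulo $F$, and finite sets $\Lambda\subset F$ and $\Phi\subset G$ with $1\in\Phi$, such that the following hold:
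\begin{itemize}
\item[(i)] each $F+\langle z_t\rangle$ is an irreducible flat;
\item[(ii)] up to scalars, the roots of $F+\langle z_1,\dots,z_4\rangle$ outside $F$ are exactly
\[
z_t-\lambda\quad(1\le t\le4,\ \lambda\in\Lambda),\qquad z_t-\phi(z_s)\quad(1\le s<t\le4,\ \phi\in\Phi).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Call a family $(z_t)$ a \emph{frame} if it is linearly independent modulo $F$ and satisfies (i). Subfamilies of frames are frames, and any $z_t$ may be replaced by its image under an element of $G$. We construct a frame and improve it in stages. At each stage its size tends to infinity with $\ell$, uniformly in $\CA$ and $F$.

\emph{Step 1: large frames exist.} Choose a base $\Delta$ with a subset $J$ spanning $F$. If a vertex of $\Delta$ has $d$ neighbours, then $2^d\le c(d+1)^2$, by Lemmas \ref{lem:graph}(iii) and \ref{lem:quadratic}. So the degrees are bounded, and some vertex has large distance $m$ from $J$. Let $\alpha_1,\dots,\alpha_m$ be the vertices outside $J$ on a shortest path to it, so that only $\alpha_1$ has a neighbour in $J$.

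Put $X=F\oplus\langle\alpha_2,\dots,\alpha_m\rangle$. By Lemma \ref{lem:polytope}, $\Pi(X,X+\langle\alpha_1\rangle)$ is a product of polytopes of dimensions $8$ and $m-1$. Choose affinely independent vertices $z_1,\dots,z_m$ with the same component in the first factor. They are linearly independent modulo $F$. Each coset $z_t+F$ contains several roots, so they form a frame.

\emph{Step 2: we may assume that each root in the span of $F$ and the frame involves at most two of the $z_t$.} This span has at most $c(m+8)^2$ hyperplanes. Fix $k$ and choose a random subframe of size $k$. A root involving three or more $z_t$ lies in the span of $F$ and the subframe with probability $O_k(m^{-3})$. So for large $m$ some subframe retains no such root.

From now on, the last hypothesis of Corollary \ref{cor:quad} holds automatically when $u_1,\dots,u_4$ are images of four distinct $z_t$ under elements of $G$.

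\emph{Step 3: we may assume that all $z_s-z_t$ with $s\ne t$ are roots.} The flat $F+\langle z_s,z_t\rangle$ is irreducible, and so is its quotient by $F$. Hence $z_t-\phi(z_s)$ is a root for some $\phi\in G$. Split the indices into two halves. After moving the $z_t$ by elements of $G$, we may assume that the difference between any $z_t$ and the first member of its half is a root or zero.

The quotient of the span of $F$ and the frame by these differences has rank $10$. So at most $100c$ elements $\phi$ occur in roots $z_t-\phi(z_s)$ with $s$ in the first half and $t$ in the second. Fix $\lfloor100c\rfloor+1$ indices in the second half. For each $s$ in the first half there are two of them, $t$ and $t'$, and some $\phi$, such that $z_t-\phi(z_s)$ and $z_{t'}-\phi(z_s)$ are roots. A fixed proportion of the $s$ share the same triple $(t,t',\phi)$, and we keep only these indices. For two of them, $s$ and $s'$, Corollary \ref{cor:quad} applied to $\phi(z_s),z_t,\phi(z_{s'}),z_{t'}$ shows that $z_s-z_{s'}$ is a root.

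\emph{Step 4: uniformity.} Factoring out all $z_s-z_t$ leaves rank $9$. So at most $81c$ vectors $\lambda\in F$ occur in roots $z_t-\lambda$. Next, for each $\phi$ which occurs in a root $z_t-\phi(z_s)$, choose one such pair $(s,t)$. By averaging, some partition of the indices into two blocks puts $s$ in the first block and $t$ in the second for at least a quarter of these $\phi$. Factoring out the differences within the blocks, we see that at most $400c$ elements $\phi$ occur.

Colour each index $t$ by its set of $\lambda$, and each pair $s<t$ by its set of $\phi$. The number of colours is bounded. By the pigeonhole principle and Ramsey's theorem there are four indices on which both colourings are constant.
\end{proof}

The emergence of a group in the next proof is reminiscent of the way in which Dowling geometries arise in the work of Kahn and Kung \cite{KK}.

\begin{proposition}
\label{prop:local}
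If $\ell$ exceeds an absolute constant, then every irreducible $8$-flat $F$ is classical.
\end{proposition}

\begin{proof}
Take $z_t$, $\Lambda$ and $\Phi$ from Lemma \ref{lem:frame}. For $\phi,\psi\in\Phi$, Corollary \ref{cor:quad} applied to $\psi\phi(z_1),\psi(z_2),z_4,\psi(z_3)$ gives $\psi\phi\in\Phi$. So $\Phi$ is a finite subgroup of $G$. It contains no nontrivial translation, and its ratios are $\pm1$. Thus $\Phi$ is trivial or is generated by a map $z\mapsto f-z$. In the second case we subtract $f/2$ from all $z_t$ and from $\Lambda$. So we have $\Phi=\{1\}$ or $\Phi=\{\pm1\}$. We make three observations.

(a). \emph{If $\Phi=\{\pm1\}$, then $\Lambda=-\Lambda$.} Let $0\ne\lambda\in\Lambda$. A root involving two of the $z_t$ has no component in $F$. So Corollary \ref{cor:quad} applies to $\lambda,z_1,-z_3,z_2$, and $z_3+\lambda$ is a root.

(b). \emph{Let $\lambda,\lambda'\in\Lambda$ be distinct, and linearly independent if $\Phi=\{\pm1\}$. Then $\lambda-\lambda'$ is a root.} Consider the $3$-flat spanned by the differences of $\lambda,z_1,\lambda',z_2$. Its roots are $z_1-z_2$, the $z_i-\mu$ with $i=1,2$ and $\mu\in\Lambda$ on the affine line through $\lambda$ and $\lambda'$, and possibly $\lambda-\lambda'$. In the chart $\lambda-\lambda'=1$ we see a square grid with one diagonal. Three values of $\mu$ would leave a rectangular region. So only $\lambda$ and $\lambda'$ occur, and Corollary \ref{cor:quad} applies.

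(c). \emph{Let $\xi\ne0$ be a linear function on $F$ whose kernel is a flat. If $\Phi=\{1\}$, then $|\xi(\Lambda)|\le2$. If $\Phi=\{\pm1\}$, then $\xi(\Lambda)$ has at most one positive element.} Indeed, in an affine chart $(F+\langle z_1,z_2\rangle)/\ker\xi$ consists of the lines of the grid $\xi(\Lambda)\times\xi(\Lambda)$ together with one, respectively both, diagonals. Any further value would leave a rectangular region; in the second case we use (a).

By Lemma \ref{lem:polytope}(ii), applied to $F\subset F+\langle z_1\rangle$, the set $\Lambda$ affinely spans $F$.

\emph{Suppose that $\Phi=\{1\}$.} Choose an affine basis $\lambda_0,\dots,\lambda_8$ of $F$ in $\Lambda$. By (b), all $\lambda_i-\lambda_j$ with $i\ne j$ are roots. So (c) applies to the linear part of each barycentric coordinate. These coordinates thus take only the values $0$ and $1$ on $\Lambda$, whence $\Lambda=\{\lambda_0,\dots,\lambda_8\}$.

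Any further root of $F$ is of the form $\sum a_i\lambda_i$ with $\sum a_i=0$ and at least three nonzero coefficients. We may assume that $a_0a_1>0$. Let $X=\langle\lambda_i-\lambda_j\mid i,j\ge2\rangle$. Then $L=F/X$ has rank $2$ and $|L|\ge4$. But its polygon in the irreducible arrangement $(F+\langle z_1\rangle)/X$ is a triangle, contrary to Lemma \ref{lem:three}(ii). So $F$ is of type $A_8$.

\emph{Suppose that $\Phi=\{\pm1\}$.} Choose a linear basis $\lambda_1,\dots,\lambda_8$ of $F$ in $\Lambda$. By (a) and (b), all $\lambda_i\pm\lambda_j$ with $i\ne j$ are roots. So (c) applies to each coordinate function, and to each sum of all eight coordinate functions with arbitrary signs. All these functions therefore take values in $\{0,\pm1\}$ on $\Lambda$. Hence $\Lambda\setminus\{0\}=\{\pm\lambda_1,\dots,\pm\lambda_8\}$.

Suppose that $\sum a_i\lambda_i$ is a root proportional to no $\lambda_i$ and no $\lambda_i\pm\lambda_j$. After changing signs and renumbering, all $a_i\ge0$ and $a_1$ is the least positive coefficient. Then $b=a_2+\dots+a_8>a_1$. Let $X$ be spanned by $z_2-\lambda_1$ and the $\lambda_i-\lambda_j$ with $i,j\ge2$, and let $x_1,x_2$ be the images of $\lambda_1,\lambda_2$ modulo $X$. In $L=(F+\langle z_2\rangle)/X$, which has rank $2$, the roots $z_2+\lambda_1$, $\lambda_2+\lambda_3$, $\lambda_1\pm\lambda_2$ and $\sum a_i\lambda_i$ become
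\[
2x_1,\quad 2x_2,\quad x_1\pm x_2,\quad a_1x_1+bx_2 .
\]
So $|L|\ge5$. But the polygon of $L$ in $(F+\langle z_1,z_2\rangle)/X$ has only the four vertices $z_1\pm x_1$, $z_1\pm x_2$. This again contradicts Lemma \ref{lem:three}(ii). So $F$ is isomorphic to some $D_8^k$.
\end{proof}

\subsection{Gluing reflections}

We use some facts which can be read off from the flats of the classical arrangements. Let $Z$ be classical of rank at least $5$, or of type $A_4$. The roots of $Z$ which lie in a flat of type $A_4$ are exactly the multiples of the $x_i-x_j$, respectively the $x_i\pm x_j$. They form an irreducible Weyl arrangement spanning $Z$, and so they determine the standard inner product on $Z$ up to a scalar. The corresponding reflections permute the flats of type $A_4$. The irreducible components of any flat of $Z$ are mutually orthogonal. Finally, an irreducible flat of $Z$ containing a flat of type $A_4$ is again of the kind considered here, and inherits its standard inner product from $Z$.

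\begin{proposition}
\label{prop:glue}
If $\ell\ge9$ and every irreducible $8$-flat is classical, then $\CA$ is classical.
\end{proposition}

\begin{proof}
Every irreducible flat of rank between $4$ and $8$ is classical, as it lies in an irreducible $8$-flat. Call a root \emph{long} if it lies in a flat of type $A_4$.

The long roots span $V^*$ and form an irreducible arrangement. To see this, order a base so that all initial segments are connected. The assertion holds for the flat spanned by the first five elements. Each later element, together with a suitable connected set of five earlier ones, spans a classical $6$-flat. The long roots in this flat span it and form an irreducible arrangement, and some of them lie in the span of the earlier elements. So the assertion follows by induction.

Let $X$ be a flat of type $A_4$ and let $\alpha\in X$ be a root. For a flat $Z\supseteq X$ of rank at most $8$, let $s^Z$ act as the orthogonal reflection in $\alpha$ on the irreducible component of $Z$ containing $X$, and as the identity on the other components. By the facts above, these maps are compatible with inclusions of flats. So
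\[
s^Z(\beta)=\beta-\alpha^\vee(\beta)\,\alpha\qquad(\beta\in Z)
\]
defines a function $\alpha^\vee$ on the set of all roots. It is linear on each $2$-flat $L$, as we may take $Z=X+L$. By Lemma \ref{lem:graph}(iv), the $s^Z$ are thus the restrictions of a single reflection $s_{\alpha,X}$ of $V^*$.

If $X'$ is another flat of type $A_4$, then $X+X'$ has rank at most $8$, so $s_{\alpha,X}(X')$ is a flat of type $A_4$. Hence the group $W$ generated by all $s_{\alpha,X}$ permutes the finitely many lines spanned by long roots. An element fixing all these lines is a scalar, by irreducibility, and its determinant is $\pm1$. So $W$ is a finite reflection group. Each reflection in $W$ is conjugate to one of the generators, so the long roots form the reflection arrangement of $W$. As $W$ is irreducible of rank at least $9$, it is of type $A_\ell$, $B_\ell$ or $D_\ell$.

If all roots are long, we are done. Let $\beta$ be a root which is not long. It lies in an irreducible $5$-flat $Z$. Then $Z\cong D_5^k$ for some $k$, and $\beta$ defines a coordinate hyperplane of $Z$. The long roots in $Z$ form a parabolic subsystem for $W$ which is irreducible of rank $5$ and has between $20$ and $24$ hyperplanes. This forces $W$ to be of type $D_\ell$, and $Z$ to be spanned by five of its coordinates $x_i$. The arrangement of type $D_5$ determines its five coordinate directions, so $\beta$ is a multiple of some $x_i$. Therefore $\CA$ is classical.
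\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Combine Propositions \ref{prop:local} and \ref{prop:glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\CA$ be irreducible and simplicial of rank $\ell\ge4$, and not classical. Then $\ell<\ell_0$ by Theorem \ref{thm:large}, and so $|\CA|\le c\,\ell_0^2$ by Lemma \ref{lem:quadratic}.
\end{proof}

\begin{thebibliography}{AHMMS20}

\bibitem[AHMMS20]{AHMMS} T.~Abe, T.~Horiguchi, M.~Masuda, S.~Murai, and T.~Sato, \emph{Hessenberg varieties and hyperplane arrangements}, J. Reine Angew. Math. \textbf{764} (2020), 241--286.

\bibitem[BS94]{BS} A.~Balog and E.~Szemer\'edi, \emph{A statistical theorem of set addition}, Combinatorica \textbf{14} (1994), 263--268.

\bibitem[BC12]{BC} M.~Barakat and M.~Cuntz, \emph{Coxeter and crystallographic arrangements are inductively free}, Adv. Math. \textbf{229} (2012), 691--709.

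\bibitem[BEZ90]{BEZ} A.~Bj\"orner, P.~Edelman, and G.~Ziegler, \emph{Hyperplane arrangements with a lattice of regions}, Discrete Comput. Geom. \textbf{5} (1990), 263--288.

\bibitem[Bou68]{Bou} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, Paris, 1968.

\bibitem[CGL85]{CGL} B.~Chazelle, L.~Guibas, and D.~T.~Lee, \emph{The power of geometric duality}, BIT \textbf{25} (1985), 76--90.

\bibitem[Cun12]{Cun12} M.~Cuntz, \emph{Simplicial arrangements with up to 27 lines}, Discrete Comput. Geom. \textbf{48} (2012), 682--701.

\bibitem[Cun26]{Cun26} M.~Cuntz, \emph{Simplicial arrangements with special vertex}, arXiv:2607.17785.

\bibitem[CH15]{CH} M.~Cuntz and I.~Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. \textbf{702} (2015), 77--108.

\bibitem[CM19]{CM} M.~Cuntz and P.~M\"ucksch, \emph{Supersolvable simplicial arrangements}, Adv. in Appl. Math. \textbf{107} (2019), 32--73.

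\bibitem[CRS19]{CRS} M.~Cuntz, G.~R\"ohrle, and A.~Schauenburg, \emph{Arrangements of ideal type are inductively free}, Internat. J. Algebra Comput. \textbf{29} (2019), 761--773.

\bibitem[Del72]{Del} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem[EOS86]{EOS} H.~Edelsbrunner, J.~O'Rourke, and R.~Seidel, \emph{Constructing arrangements of lines and hyperplanes with applications}, SIAM J. Comput. \textbf{15} (1986), 341--363.

\bibitem[Ele97]{Ele} G.~Elekes, \emph{On linear combinatorics I. Concurrency---an algebraic approach}, Combinatorica \textbf{17} (1997), 447--458.

\bibitem[GKW09]{GKW} J.~Geelen, J.~P.~S.~Kung, and G.~Whittle, \emph{Growth rates of minor-closed classes of matroids}, J. Combin. Theory Ser. B \textbf{99} (2009), 420--427.

\bibitem[Gei19]{Geis} D.~Geis, \emph{On simplicial arrangements in $\mathbb P^3(\mathbb R)$ with splitting polynomial}, preprint, 2019.

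\bibitem[Gr71]{Gr71} B.~Gr\"unbaum, \emph{Arrangements of hyperplanes}, Proc. Second Louisiana Conf. on Combinatorics, Graph Theory and Computing, Baton Rouge, 1971, 41--106.

\bibitem[Gr09]{Gr09} B.~Gr\"unbaum, \emph{A catalogue of simplicial arrangements in the real projective plane}, Ars Math. Contemp. \textbf{2} (2009), 1--25.

\bibitem[GS84]{GS} B.~Gr\"unbaum and G.~C.~Shephard, \emph{Simplicial arrangements in projective 3-space}, Mitt. Math. Sem. Giessen \textbf{166} (1984), 49--101.

\bibitem[KK82]{KK} J.~Kahn and J.~P.~S.~Kung, \emph{Varieties of combinatorial geometries}, Trans. Amer. Math. Soc. \textbf{271} (1982), 485--499.

\bibitem[MS22]{MS} S.~Manecke and R.~Sanyal, \emph{Inscribable fans II: Inscribed zonotopes, simplicial arrangements, and reflection groups}, preprint, 2022.

\bibitem[Mel41]{Mel} E.~Melchior, \emph{\"Uber Vielseite der projektiven Ebene}, Deutsche Math. \textbf{5} (1941), 461--475.

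\bibitem[MR19]{MR} T.~M\"oller and G.~R\"ohrle, \emph{Counting chambers in restricted Coxeter arrangements}, Arch. Math. \textbf{112} (2019), 347--359.

\bibitem[OT92]{OT} P.~Orlik and H.~Terao, \emph{Arrangements of hyperplanes}, Springer-Verlag, 1992.

\bibitem[PT24]{PT} D.~Panov and G.~Tahar, \emph{Simplicial arrangements with few double points}, preprint, 2024.

\bibitem[R\"oh17]{Roe} G.~R\"ohrle, \emph{Arrangements of ideal type}, J. Algebra \textbf{484} (2017), 126--167.

\bibitem[Sol66]{Sol} L.~Solomon, \emph{The orders of the finite Chevalley groups}, J. Algebra \textbf{3} (1966), 376--393.

\bibitem[ST83]{ST} E.~Szemer\'edi and W.~T.~Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983), 381--392.

\bibitem[TV06]{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
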